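\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks[1]

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\title[SOURCE-TYPE SOLUTIONS OF THE THIN-FILM EQUATION]{GLOBAL STABILITY AND UNIQUENESS OF SOURCE-TYPE SOLUTIONS OF THE THIN-FILM EQUATION WITH STRONG SLIPPAGE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Droplets governed by the thin-film equation $h_t+(h^nh_{yyy})_y=0$ are expected to become self-similar for large times. The known proofs require the linear mobility $n=1$. We prove the conjecture throughout the strong slippage range $1<n<2$, endpoints included. Every strong solution of finite mass converges to the source-type solution, with no assumption on size, symmetry, support or moments, and the rate is algebraic for compactly supported solutions. We also prove that the source-type solution is the only strong solution starting from a Dirac mass. In von Mises coordinates the nonlinear mobility appears as a convection toward the contact points. We combine its sign with a sharp Hardy-type inequality, whose weight is the solution itself, to construct a global Lyapunov functional.
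\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
The height $h\ge0$ of a thin viscous film that spreads on a solid under surface tension obeys
\begin{equation}\label{tfe}
h_t+(h^nh_{yyy})_y=0,\qquad t>0,\quad y\in\R .
\end{equation}
The exponent $n$ records the slip condition at the solid. The value $n=1$ describes a Hele-Shaw cell, $n=2$ corresponds to Navier slip, and $1<n<2$ is the regime of strong slippage. We consider complete wetting, in which the film meets the solid at zero angle. The equation has no comparison principle. It dissipates the surface energy $E$ at the rate $D$, where
\[
E(u)=\frac12\int_\R u_y^2\,dy,\qquad D(u)=\int_{\{u>0\}}u^nu_{yyy}^2\,dy .
\]

The self-similar solutions of constant mass were constructed in \cite{BPW}. After a normalization, the part of that result which we need is the following.

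\begin{thm}[Bernis--Peletier--Williams]\label{bpw}
Let $0<n<3$. There is an even function $H\in C^1(\R)$, positive and smooth on $(-1,1)$ and zero elsewhere, such that $H^{n-1}H'''=x$ on $(-1,1)$.
\end{thm}

Put $M=\int H$. The \emph{source-type solution}
\begin{equation}\label{source}
h_*(t,y)=\frac1{\Lambda}H\Big(\frac y\Lambda\Big),\qquad \Lambda=\Lambda(t)=\big((n+4)t\big)^{\frac1{n+4}},
\end{equation}
solves \eqref{tfe} and tends to $M\delta_0$ as $t\to0$. The symmetry $h\mapsto ch(c^nt,y)$ reduces any positive mass to $M$, so we fix this mass from now on.

\begin{defn}\label{strong}
Let $\cU$ be the set of nonnegative $u\in L^1(\R)\cap H^1(\R)\cap C^1(\R)$ such that $\int u=M$, $u\in H^3_{\rm loc}(\{u>0\})$ and $D(u)<\infty$. A \emph{strong solution} is a function $h\in C((0,\infty);L^1(\R))\cap L^\infty_{\rm loc}((0,\infty);H^1(\R))$ with the following properties.
\begin{itemize}
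\item[(1)] Outside a null set of times, $h(t)\in\cU$ and
\begin{equation}\label{enin}
E(h(t_2))+\int_{t_1}^{t_2}D(h(t))\,dt\le E(h(t_1))\qquad(0<t_1<t_2).
\end{equation}
\item[(2)] $h_t+(\mathbf 1_{\{h>0\}}h^nh_{yyy})_y=0$ in the sense of distributions.
\end{itemize}
The times outside the null set in \textup{(1)} are called \emph{regular}.
\end{defn}

The condition $h(t)\in C^1$ expresses the zero contact angle. Without it, the parabolas $c(1-y^2)_+$ would be steady states. For compactly supported $H^1$ data, strong solutions are constructed in \cite{BF,BBD,BP,B1,B2}. The energy inequality is often stated only for $t_1=0$. It holds for almost every $t_1$ because the entropy estimates make the approximations converge strongly in $L^2_tH^1_y$. Our theorems use only Definition \ref{strong}, which allows the film to rupture and to consist of infinitely many droplets.

We address two questions. Does $h_*$ attract every strong solution as $t\to\infty$? Is it the only strong solution with initial datum $M\delta_0$?

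\subsection{Related works}
Both questions are well understood for $n=1$, where $H=(1-x^2)_+^2/24$ \cite{SH}. Carrillo--Toscani \cite{CT} proved convergence in $L^1$ at the optimal rate by means of the entropy of a porous medium equation. Carlen--Ulusoy \cite{CU} used the sum of the energy and the second moment as a Lyapunov functional. Matthes--McCann--Savar\'e \cite{MMS} treated all dimensions through the Wasserstein gradient flow structure. Regularity and finer asymptotics near $h_*$ were obtained by Gnann \cite{G}, Seis \cite{S} and Seis--Winkler \cite{SW}. More recently, Gnann--Ibrahim \cite{GI} used mass coordinates to prove stability of the self-similar profile when gravity is added, still with linear mobility. Uniqueness for Dirac data with $n=1$ is due to Majdoub--Masmoudi--Tayachi \cite{MMT}.

For $n\ne1$ the profile is not explicit and the link with the porous medium equation is lost. Bernis \cite{B1,B2} obtained bounds on decay and spreading with the self-similar exponents, but such bounds do not identify a limit. Bernoff--Witelski \cite{BW} gave numerical evidence of stability. The behavior of $H$ at the contact points was analyzed in \cite{GGO,BGK}, and the conjecture that $h_*$ governs the large-time dynamics is recorded in \cite{BGK}. Classical solutions near travelling waves or steady states were constructed in \cite{GGKO,GW}. The uniqueness problem is discussed in \cite{DF}. Taranets--Chugunova \cite{TC} prove uniqueness in a restricted class of weak solutions, and their result applies to $h_*$ restarted at a positive time. We know of no published answer to either question for any $n\neq1$.

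Our method comes from another problem. Li--Wang \cite{LW} proved stability of the suction profile of the steady Prandtl equations. Building on the quotient estimates of Iyer \cite{I}, they compare the solution with the profile at equal values of the von Mises variable. They then exploit a convection directed toward the wall, and control the degeneracy there by a Hardy inequality whose exact constant matters. We follow the same plan for \eqref{tfe}. The estimates in \cite{LW} concern small perturbations of a second-order equation, and none of them is used below.

\subsection{Formulation and main results}
\emph{Throughout the paper, $1\le n\le2$ and $a=\frac23(n-1)$.} For $u\in\cU$ we introduce the von Mises variable, the new unknown and the stress:
\[
\xi(y)=\int_{-\infty}^yu,\qquad w=u^{3/2},\qquad \sigma=\mathbf 1_{\{u>0\}}\Big(\frac12u_y^2-uu_{yy}\Big).
\]
The components of $\{u>0\}$ are mapped onto disjoint intervals of total length $M$. We regard $w$ and $\sigma$ as functions of $\xi\in(0,M)$, equal to zero outside these intervals. On each of them $\sigma_y=-uu_{yyy}$, and
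\begin{equation}\label{vm}
w_{\xi\xi}=-\frac32\sigma w^{-5/3},\qquad E=\frac29\int_0^Mw_\xi^2\,d\xi,\qquad D=\int_0^Mw^a\sigma_\xi^2\,d\xi .
\end{equation}
In particular $w\in H^1_0(0,M)$.

Next we label each mass level by its position in the profile. That is, we define $x=x(y)\in[-1,1]$ by $\xi=\bar\xi(x):=\int_{-\infty}^xH$. Let $\bar w=H(x)^{3/2}$ and
\[
K=\frac w{\bar w},\qquad \rho=H^{2-n},\qquad Q(x)=\int_x^1x'\rho(x')\,dx' .
\]
Integrals without limits are taken in $x$ over $(-1,1)$. Then $D=\int K^a\sigma_x^2/\rho$, and we set
\begin{equation}\label{PBA}
P=\int\frac{K^a\sigma_xQ_x}\rho,\qquad B=\int\frac{K^aQ_x^2}\rho,\qquad A=\int\frac{K^a(\sigma_x-Q_x)^2}\rho=D-2P+B .
\end{equation}
These are finite by Lemma \ref{point}. Our Lyapunov functional is
\[
F=E+L-4E(H),\qquad L(u)=\int_\R Q(x(y))\,dy\in(0,\infty].
\]
The weighted length $L$ is finite if $u$ has compact support. Since $dy=K^{-2/3}dx$ on $\{u>0\}$, it dominates the truncated length in
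\[
J=\min\{K^{-2/3},4\},\qquad L^\flat=\int QJ,\qquad F^\flat=E+L^\flat-4E(H).
\]
Lemma \ref{energy} will give
\begin{equation}\label{coer}
\frac29\|(w-\bar w)_\xi\|_{L^2(0,M)}^2\le F^\flat\le F .
\end{equation}
Finally, the rescaling of a strong solution $h$ is
\[
u(\tau,y)=\Lambda h(t,\Lambda y),\qquad \tau=\log\Lambda(t)\in\R .
\]

All our results rest on the following inequality, which involves no smallness.

\begin{thm}\label{Main}
Every $u\in\cU$ satisfies
\begin{equation}\label{main}
D-P-3E+L^\flat\ge\frac12A+\frac1{28}F^\flat .
\end{equation}
\end{thm}

The second theorem is the resulting decay in von Mises coordinates.

\begin{thm}\label{Main2}
Let $h$ be a strong solution. For all regular times $\tau_1<\tau_2$,
\[
F(u(\tau_2))\le e^{-(\tau_2-\tau_1)/28}F(u(\tau_1)).
\]
Whether or not $F$ is finite, $F^\flat(u(\tau))\to0$ as $\tau\to\infty$ through regular times.
\end{thm}

The last two theorems answer the two questions in physical coordinates.

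\begin{thm}\label{Main3}
Every strong solution satisfies
\begin{equation}\label{conv}
\|h(t)-h_*(t)\|_{L^1}+\Lambda\|h(t)-h_*(t)\|_{L^\infty}+\Lambda^{3/2}\|\partial_y(h(t)-h_*(t))\|_{L^2}\to0\quad\text{as }t\to\infty .
\end{equation}
If $L(h(t_0))<\infty$ for some $t_0>0$, in particular if $h(t_0)$ has compact support, then the left-hand side is $O(t^{-\kappa})$ for an absolute constant $\kappa>0$.
\end{thm}

\begin{thm}\label{Main4}
If a strong solution satisfies $h(t)\to M\delta_0$ in the sense of distributions as $t\to0$, then $h=h_*$.
\end{thm}

\begin{remark}
The limit \eqref{conv} requires no information about the initial datum. Theorem \ref{Main4} requires no bound on the support or the moments of $h$, and none on the growth of its energy as $t\to0$.
\end{remark}

\begin{remark}
We do not claim that the rates are optimal. Translates of $h_*$ show that $\kappa$ cannot exceed $1/(n+4)$. The proof uses $n\ge1$ for the direction of the convection and $n\le2$ for the size of several constants. It does not cover other exponents.
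\end{remark}

\subsection{Main idea}
The computations in this subsection are formal and serve as a guide.

1. Let $x+\phi(\tau,x)$ be the rescaled position of the mass level $x$. The linearized equation is
\[
\phi_\tau+\phi+(n-1)x\phi_x+\frac1\rho\big[(H^2\phi_{xx})_{xx}-4(Q\phi_x)_x\big]=0 .
\]
The convection $(n-1)x\phi_x$ is the only part that is not symmetric in $L^2(\rho\,dx)$. For $n>1$ it points toward the degenerate endpoints, as the suction does in \cite{LW}. At the nonlinear level, the weight $Q$ makes $H$ the minimizer of $E+L$, and
\[
-\frac{dF}{d\tau}=D-P-3E+L=\frac12A+\frac12(D-B-6E+2L).
\]
We must show that the last bracket is nonnegative. The convection will contribute the term $F_3$ in \eqref{Fi}, which has the sign of $n-1$.

2. A large solution may degenerate anywhere, so a Hardy inequality with a weight fixed by the profile does not suffice. Instead we take $w^{1-a}$ as a ground state. By \eqref{vm}, this yields
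\begin{equation}\label{hardy0}
\int_0^Mw^a\sigma_\xi^2\,d\xi\ge\frac32(1-a)\int_0^M\sigma_+^3\,w^{a-8/3}\,d\xi .
\end{equation}
This is related to the integral inequalities of Bernis \cite{B3}. Equality holds for $n=1$ and $u=H$, and we need both the exact constant and the remainder. We then add further exact derivatives, in the spirit of the systematic integration by parts of \cite{La,JM}. This reduces Theorem \ref{Main} to two algebraic inequalities in two variables. The profile enters through three bounds, which we derive from its differential equation in Lemma \ref{profile}.

3. Inequality \eqref{hardy0} also bounds the rescaled energy by a constant independent of the solution. This lets us truncate $L$ and treat arbitrary tails. For Dirac data it shows that $F$ stays bounded as $\tau\to-\infty$, so Theorem \ref{Main2} forces $F\equiv0$. The use of a decay estimate in self-similar variables to prove uniqueness goes back to \cite{MMT}.

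\subsection{Notations}
We write $f\lesssim g$ if $f\le Cg$ with $C$ depending only on $n$, and $f\sim g$ if $f\lesssim g\lesssim f$. We put $d=1-|x|$ and
\begin{equation}\label{exps}
\gamma=1-a=\frac{5-2n}3,\quad \nu=a+\frac{16}3,\quad \lambda=\frac{2\nu}3,\quad \vartheta=\frac6\nu=\frac9{n+7},\quad j=\lambda+\gamma-\frac83=\frac{19-2n}9 .
\end{equation}
The profile is described by the functions
\[
\eta=\frac Q\rho,\qquad \beta=-\frac{3\gamma}2\,\frac{\eta H'}H,\qquad b=x-\beta,\qquad T=\frac{3\gamma}2\,\frac{\eta^2Q}{H^2}.
\]
A dot stands for $\eta\,\partial_x$, so that $(Qf)_x=\rho(\dot f-xf)$. On $\{K>0\}$ we describe $u$ by
\[
S=\frac\sigma{QK^{8/3}},\quad V=\frac{\sigma_x}{\rho K^{8/3}},\quad Z=\frac{\dot K}K,\quad U=\beta-\gamma Z,\quad k=K^{\nu/6},\quad s=k^2S_+ .
\]
Thus $K=k^\vartheta$, $K^\lambda=k^4$, $K^\nu=k^6$ and $D=\int\rho K^\nu V^2$. Lastly, $\br p=(k^p-1)/p$ and $\br0=\log k$. For fixed $k>0$, $\br p$ is nondecreasing in $p$.

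\section{Global Dissipation Inequality}

\subsection{Useful estimates}

\begin{lem}\label{stress}
If $u\in\cU$, then $\sigma\to0$ at both ends of every component of $\{u>0\}$.
\end{lem}

\begin{proof}
On a component, $\int\sigma_y^2\,dy\le\|u\|_{L^\infty}^{2-n}D$, so $\sigma$ is uniformly continuous there. Suppose that $|\sigma|\ge\delta$ on a subinterval $I$. Since $(\sqrt u)_{yy}=-\sigma/(2u^{3/2})$, the second difference of $\sqrt u$ over $I$ gives $\max_Iu\ge\frac14\sqrt\delta\,|I|$. At a finite endpoint $y_0$ we have $u=o(|y-y_0|)$, because $u$ is nonnegative and $C^1$. At an infinite endpoint we have $u\to0$. In either case $\sigma$ must tend to zero.
\end{proof}

\begin{lem}\label{basic}
On $(-1,1)$ we have $Q=\frac12H'^2-HH''$, $Q\sim\rho d$ and $H^n\gtrsim d^3$. The functions $\eta,\beta,b,T$ are bounded. On $[0,1)$ the quotient $\beta/\eta$ increases from $0$, and neither $\beta/\eta$ nor $1/\eta$ is integrable near $1$.
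\end{lem}

\begin{proof}
The profile belongs to $\cU$, and its stress has derivative $-x\rho$. By Lemma \ref{stress} this stress is $Q$. Hence $(\sqrt H)''=-Q/(2H^{3/2})<0$.

Let $x\ge0$. By concavity, $H$ decreases, $-H'/H$ increases and is at most $2/d$, and $H\ge H(x)/4$ on $[x,x+d/2]$. It follows that $\rho d\lesssim Q\le\rho d$. On the same interval $-(\sqrt H)''\gtrsim dH(x)^{1/2-n}$, so the second difference of $\sqrt H$ gives $H(x)^n\gtrsim d^3$. Consequently $\eta\le d$, $0\le\beta\le3$ and $T\lesssim d^3H^{-n}\lesssim1$. Finally, $\beta/\eta$ is a positive multiple of $-(\log H)'$.
\end{proof}

The function $W=-H'/H$ satisfies $W'=\frac12W^2+Q/H^2$, and $\eta'=-x+(2-n)\eta W$. With $r=\frac{2n-3}{5-2n}\in[-\frac13,1]$, these equations become
\begin{equation}\label{ode}
\dot\beta=T-\beta b,\qquad \dot b=\eta-T+\beta b,\qquad \dot\eta=-\eta\Big(b+\frac{1+r}2\beta\Big),\qquad \dot T=T(r\beta-3b).
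\end{equation}

\begin{lem}\label{profile}
On $(-1,1)$,
\begin{equation}\label{prof}
a\vartheta(x^2-b^2)\ge2b^2,\qquad T\ge\frac12\eta,\qquad T\ge\frac25\eta+2b^2 .
\end{equation}
\end{lem}

\begin{proof}
By parity we work on $[0,1)$, where $b(0)=\beta(0)=0$. Put $\Theta=T/\eta$ and $b_1=\frac{n-1}{4-n}$. By \eqref{ode},
\begin{equation}\label{ode2}
b'=1-\Theta+\frac\beta\eta b,\qquad \dot\Theta=\Theta\Big(\frac{1+3r}2\beta-2b\Big)=\frac{2-a}\gamma\,\Theta\,(b_1x-b).
\end{equation}
In Steps 1--3, $(x_1,x_2)$ denotes a component of the set where the claim fails, so equality holds at $x_1$. Each contradiction comes from Lemma \ref{basic}.

{\it Step 1: $b\le b_1x$.} We have $b'(x_1)\ge b_1$. On $(x_1,x_2)$ the function $\Theta$ decreases, and $\beta b/\eta$ exceeds its value at $x_1$. Hence $b'>b_1$ there. So $x_2=1$, and $b$ is positive and increasing. Now $b'\ge\beta b/\eta-\Theta(x_1)$ makes $b$ unbounded, which is impossible.

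The claim shows that $\Theta$ is nondecreasing. Since $\Theta(0)=1-b'(0)\ge1-b_1$, we obtain
\begin{equation}\label{st1}
b\le\frac{1+3r}4\beta,\qquad \Theta\ge\frac4{5+3r}\ge\frac12 .
\end{equation}

{\it Step 2: $b\ge0$.} We have $b'(x_1)\le0$, so $\Theta\ge\Theta(x_1)\ge1$ on $(x_1,x_2)$. Then $b'\le\beta b/\eta<0$. Thus $x_2=1$ and $b\to-\infty$, which is impossible.

For $n=1$ we conclude that $b=0$. For $n>1$, the bounds $0\le b\le b_1x$ give
\[
a\vartheta(x^2-b^2)\ge\frac{18(5-2n)}{(n-1)(n+7)}\,b^2\ge2b^2 .
\]

{\it Step 3: $3b\ge r\beta$.} We may assume $r>0$. The claim is then $b\ge b_0x$ with $b_0=\frac r{3+r}\le\frac14$. On $[x_1,x_2)$,
\[
\eta(b-b_0x)'=(1-b_0)\eta-T+b(x-b)\le(1-b_0)(\eta+b_0x^2)-T=:G,
\]
with equality at $x_1$. Hence $G(x_1)\le0$. By \eqref{ode}, $\eta'\le-x/2$, and $T$ is strictly increasing on $(x_1,x_2)$. So $G$ is strictly decreasing. Again $x_2=1$ and $b\to-\infty$, which is impossible.

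{\it Step 4.} Let $\Phi=T-\frac25\eta-2b^2$. By \eqref{st1} we have $\Phi\ge-2b^2$, and by \eqref{ode},
\[
\dot\Phi=T(r\beta+b)+\frac\eta5\big((1+r)\beta-18b\big)-4\beta b^2 .
\]
The right-hand side increases with $r$. Both \eqref{st1} and Step 3 remain true with $\max\{r,0\}$ in place of $r$, and we make this replacement. Where $\Phi<0$ we get
\begin{align*}
\dot\Phi&\le\Phi(r\beta+b)+\frac\eta5\big((1+3r)\beta-16b\big)-2b^2\big((2-r)\beta-b\big)\\
&\le\beta\Big[r\Phi+\frac{3-7r}{15}\eta-\frac72(1-r)b^2\Big].
\end{align*}
If $r\ge\frac37$, the bracket is at most $\frac37\Phi$. If $r\le\frac37$, then $\Theta\ge\frac7{11}$, so $\Phi<0$ implies $\eta<\frac{110}{13}b^2$. The bracket is then at most $(\frac{22}{13}-2)b^2\le\frac2{13}\Phi$. In both cases $\Phi'\le\frac17(\beta/\eta)\Phi$ wherever $\Phi<0$. One negative value would therefore force $\Phi\to-\infty$. Hence $\Phi\ge0$.
\end{proof}

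For the rest of this section we fix $u\in\cU$. A \emph{component} now means a component of $\{K>0\}$, which is an open subset of $(-1,1)$ of full measure. Inserting $w=\bar wK$ into \eqref{vm} gives, on each component,
\begin{equation}\label{ell}
(H^2K_x)_x=\frac32QK(1-S).
\end{equation}
Together with \eqref{ode} and the definitions, this yields
\begin{equation}\label{dyn}
\dot S=V+\Big(x-\frac83Z\Big)S,\qquad \gamma\dot Z=(\beta-\gamma b)Z-\gamma Z^2+T(1-S),\qquad \dot U=TS-(b+Z)U .
\end{equation}

\begin{lem}\label{energy}
Let $\Gamma=\frac13(K^2-1)+J-1$. Then
\[
F^\flat=\frac29\int H^2K_x^2+\int Q\Gamma,\qquad \Gamma\ge\frac13(K-1)^2,\qquad \Gamma\gtrsim(J-1)^2,
\]
and \eqref{coer} holds.
\end{lem}

\begin{proof}
Since $\bar w_{\xi\xi}=-\frac32Q\bar w^{-5/3}$, an integration by parts shows that
\[
\frac29\int_0^M(\bar wf)_\xi^2\,d\xi=\frac29\int H^2f_x^2+\frac13\int Qf^2
\]
for compactly supported $f$. By density this holds whenever $\bar wf\in H_0^1(0,M)$. The choices $f=K$ and $f=1$ give the formula for $F^\flat$.

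If $J<4$, then $J-1\ge-\frac23(K-1)$, which is the first bound on $\Gamma$. The second follows from $\Gamma=\frac13(J^{-3}-1)+J-1$, which is uniformly convex in $J\in(0,4]$ with minimum $0$ at $J=1$. If $J=4$, then $K<1$ and $\Gamma\ge\frac83$, so both bounds hold. The choice $f=K-1$ now gives \eqref{coer}.
\end{proof}

\begin{lem}\label{point}
On $\{K>0\}$,
\begin{equation}\label{kbound}
Qk^6+Qk^2s^2\lesssim D .
\end{equation}
At the right endpoint of each component, $\limsup Qk^2s^2U\le0$. At the left endpoint, $\liminf Qk^2s^2U\ge0$. Moreover, for $0<\epsilon\le1$,
\begin{equation}\label{Bbound}
B\lesssim D^{a/\nu},\qquad \int_{\{Q\le\epsilon\}}\frac{K^aQ_x^2}\rho\,dx\lesssim\epsilon^{8/9}D^{a/\nu}.
\end{equation}
\end{lem}

\begin{proof}
1. Let $(\xi_-,\xi_+)$ be a component of $\{w>0\}$, and let $\xi_0$ be a point of it with $\sigma(\xi_0)>0$. By Lemma \ref{stress}, $\sigma$ has a first zero $\xi_1\in(\xi_0,\xi_+]$. On $[\xi_0,\xi_1]$ the function $w$ is concave and nonnegative, so
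\[
w(\xi)\ge w(\xi_0)\frac{\xi_1-\xi}{\xi_1-\xi_0},\qquad -w_\xi(\xi_0)(\xi_1-\xi_0)\le w(\xi_0).
\]
The first inequality and the Cauchy--Schwarz inequality give
\begin{equation}\label{cs}
\gamma\,\sigma(\xi_0)^2w(\xi_0)^a\le(\xi_1-\xi_0)\int_{\xi_0}^{\xi_+}w^a\sigma_\xi^2\,d\xi .
\end{equation}
Since $U=-\gamma\dot w/w$, the second one then gives, at $\xi_0$,
\[
Qk^2s^2U=-\gamma\sigma_+^2w^{a-1}w_\xi\le\int_{\xi_0}^{\xi_+}w^a\sigma_\xi^2\,d\xi .
\]
The right-hand side tends to zero as $\xi_0\to\xi_+$. The left endpoint is treated by reflection.

2. Let $f=\xi(M-\xi)$. By \eqref{cs} and its reflection, $\sigma_+^2w^a\lesssim Df$. Hence $-w_{\xi\xi}\lesssim(Df)^{1/2}w^{1-\nu/2}$ on $\{w>0\}$. Note that $D>0$, since otherwise $\sigma=0$ and $w$ would be affine on each component. Put $\hat w=CD^{1/\nu}f^{5/\nu}$. Because $5/\nu<1$, we have $-\hat w_{\xi\xi}\gtrsim CD^{1/\nu}f^{5/\nu-2}$. For large $C$, the difference $w-\hat w$ is therefore convex on each component of $\{w>\hat w\}$, and it vanishes at the ends of that component. So $w\le\hat w$.

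Now $f\lesssim Hd$ and $\bar w^\nu=H^{n+7}$. By Lemma \ref{basic},
\[
Qk^6\lesssim Dd^6H^{-2n}\lesssim D,\qquad Qk^2s^2=\frac{\sigma_+^2K^a}Q\lesssim\frac{D\rho d}Q\lesssim D .
\]

3. We have $Q_x^2/\rho\le|Q_x|$ and $K^a\lesssim(D/Q)^{a/\nu}$, where $a/\nu\le\frac19$. Integration gives \eqref{Bbound}.
\end{proof}

The next lemma is the Hardy-type inequality \eqref{hardy0} in the variable $x$, with its remainder.

\begin{lem}\label{hardy}
Almost everywhere on $\{K>0\}$,
\begin{equation}\label{hid}
K^\nu V^2+\frac1\rho\big(Qk^2s^2U\big)_x=K^\nu(V+S_+U)^2+Ts^3 .
\end{equation}
Consequently $\int\rho Ts^3\le D$, the function $QK^2S$ is integrable, and
\begin{equation}\label{ED}
3E=\int QK^2S\lesssim D^{\frac3{n+7}} .
\end{equation}
\end{lem}

\begin{proof}
The identity is trivial almost everywhere on $\{S\le0\}$. On $\{S>0\}$, \eqref{dyn} gives
\[
\frac1\rho(QK^\nu S^2U)_x=K^\nu\Big[2SUV+TS^3+S^2U\Big(x-b+\big(\nu-\tfrac{19}3\big)Z\Big)\Big],
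\]
and the last parenthesis equals $U$. This proves \eqref{hid}. We integrate it over each component. The boundary terms have a favorable sign by Lemma \ref{point}, so $\int\rho Ts^3\le D$.

By \eqref{prof}, $\int Qs^3\le2D$. H\"older's inequality and \eqref{kbound} now give
\[
\int_\R\sigma_+\,dy=\int QK^2S_+=\int Qk^{2\vartheta-2}s\le\Big(\int Qs^3\Big)^{1/3}\Big(\int Qk^{3\vartheta-3}\Big)^{2/3}\lesssim D^{\vartheta/3}.
\]
On $\{u>0\}$ we have $\sigma=\frac32u_y^2-(uu_y)_y$, and $uu_y\to0$ along a sequence at each end of each component. Hence $\sigma_-$ is also integrable in $y$, and $\int_\R\sigma\,dy=3E$.
\end{proof}

\subsection{Proof of Theorem \ref{Main}}
By \eqref{ED},
\begin{equation}\label{lagr}
D-B-6E+2L^\flat=\int\rho\cL,\qquad \cL=K^\nu V^2-x^2K^a-2\eta K^2S+2\eta J .
\end{equation}
We shall add to $\rho\cL$ the derivative of
\begin{equation}\label{W}
\cW=Q\big[k^2s^2U+2bk^2s+\gamma k^4Z+\beta G_1(k)+bG_2(k)\big],
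\end{equation}
where
\[
G_1=-1-a\vartheta\br4,\qquad G_2=-2+2\gamma\vartheta\br4-2j\vartheta\br3 .
\]
The result is expressed through the constant
\begin{equation}\label{m}
m=\frac{10n+4}{n+7}=6-2j\vartheta=4-a\vartheta-2\gamma\vartheta
\end{equation}
and the following functions of $k>0$ and $s\ge0$:
\begin{equation}\label{Fi}
\begin{aligned}
F_1&=(s-k)^2(s+2k)+m(\br4-\br3),\\
F_2&=2j\vartheta\br3-2\gamma\vartheta\br4-2\br2-a\vartheta\br{a\vartheta}-3(s-k)^2,\\
F_3&=a\vartheta(\br4-\br{a\vartheta}),\\
F_4&=2(k^2-k^{2\vartheta-2})s+2\gamma\vartheta\br4-2j\vartheta\br3+2(J-1),\\
\Psi&=\big(\tfrac25m+2\gamma\vartheta\big)\br4+\tfrac35m\br3-2(k^{2\vartheta-1}-1)+2(J-1).
\end{aligned}
\end{equation}
Lemma \ref{alg} in Appendix A contains the elementary inequalities that they satisfy. In particular $\Psi\ge0$.

\begin{lem}\label{calib}
Almost everywhere on $\{K>0\}$,
\[
\rho\cL+\cW_x\ge\cR:=\frac2{81}(\lambda-1)H^2K^{\lambda-2}K_x^2+\frac1{21}Q\Psi+\frac15Q(1-k)_+(s-k)_+ .
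\]
\end{lem}

\begin{proof}
The first term of $\cW$ is covered by \eqref{hid}. Put $\tilde V=V+S_+U$. On $\{S>0\}$ we have $\dot S=\tilde V+(b-(\frac83-\gamma)Z)S$, and \eqref{ode} gives
\[
\rho^{-1}(2Qbk^2s)_x=2(\eta-T)k^2s+2jbk^2sZ+2bk^4\tilde V .
\]
The left-hand side vanishes almost everywhere on $\{S\le0\}$. For either sign of $S$, \eqref{ode} and \eqref{dyn} give
\begin{align*}
\rho^{-1}(\gamma Qk^4Z)_x&=k^4\big[\gamma(\lambda-1)Z^2+(a\beta-2\gamma b)Z+T(1-S)\big],\\
\rho^{-1}(Q\beta G_1)_x&=(T-x^2+b^2)G_1-a\beta k^4Z,\\
\rho^{-1}(QbG_2)_x&=(\eta-T-b^2)G_2+b(2\gamma k^4-2jk^3)Z .
\end{align*}
We add these identities to $\cL$. On $\{S>0\}$ we use $k^6\tilde V^2+2bk^4\tilde V\ge-b^2k^2$. On $\{S\le0\}$ we discard the nonnegative terms $k^6V^2$, $-Tk^4S$ and $-2\eta K^2S$. In both cases,
\begin{align*}
\cL+\rho^{-1}\cW_x\ge{}&\gamma(\lambda-1)k^4Z^2+2jb(s-k)k^2Z+T\big[s^3-3k^2s+k^4+G_1-G_2\big]\\
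&-b^2\big[k^2+G_2+K^a\big]-(x^2-b^2)\big[G_1+K^a\big]\\
&+\eta\big[2(k^2-k^{2\vartheta-2})s+G_2+2J\big].
\end{align*}

The mixed term is at least $-3b^2(s-k)^2-\frac13j^2k^4Z^2$. We claim that $j^2\le\frac{25}9\gamma(\lambda-1)$. This reads $3(19-2n)^2\le25(5-2n)(4n+19)$. It holds at $n=1$ and $n=2$, and hence in between by convexity. Using \eqref{m}, we arrive at
\begin{equation}\label{channels}
\cL+\rho^{-1}\cW_x\ge\frac2{27}\gamma(\lambda-1)k^4Z^2+TF_1+b^2F_2+(x^2-b^2)F_3+\eta F_4 .
\end{equation}
We have $F_1\ge0$ and $\br4-\br{a\vartheta}\ge\br4-\br1\ge0$. By \eqref{prof}, the sum of the last four terms in \eqref{channels} is at least
\[
b^2\big[2F_1+F_2+2(\br4-\br1)\big]+\eta\big[\tfrac25F_1+F_4\big].
\]
By \eqref{alg1} and \eqref{alg2}, this is at least $\eta[\frac1{21}\Psi+\frac15(1-k)_+(s-k)_+]$. Finally,
\[
\gamma\rho k^4Z^2=\frac{2T}{3\eta}H^2K^{\lambda-2}K_x^2\ge\frac13H^2K^{\lambda-2}K_x^2 .
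\]
Multiplying \eqref{channels} by $\rho$ gives the lemma.
\end{proof}

\begin{lem}\label{integ}
We have $\int\cR\le D-B-6E+2L^\flat$.
\end{lem}

\begin{proof}
Let $\cW_0=Q[\beta G_1(0)+bG_2(0)]$. By \eqref{ode} and Lemma \ref{basic}, this function is Lipschitz on $[-1,1]$ and vanishes at $\pm1$. Let $(x_-,x_+)$ be a component. We claim that
\begin{equation}\label{bdry}
\liminf_{x\to x_+}(\cW-\cW_0)\le0 .
\end{equation}

The first term in \eqref{W} has nonpositive upper limit by Lemma \ref{point}. By \eqref{kbound}, $Q(k^2s+k^4)\lesssim k(DQ)^{1/2}$. This tends to zero, because $k\to0$ if $x_+<1$, while $k\lesssim(D/Q)^{1/6}$ and $Q\to0$ if $x_+=1$. For the same reasons $Qk^3\to0$.

It remains to show that $Qk^4Z=\lambda^{-1}Q\eta(k^4)_x$ has nonpositive lower limit. For $x_+<1$ this follows from $k\to0$. For $x_+=1$, suppose that $Q\eta(k^4)_x\ge\delta>0$ near $1$. Then $(k^4)_x\ge\delta(1/Q)_x$, which contradicts $Qk^4\to0$. This proves \eqref{bdry}.

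By reflection, $\limsup_{x\to x_-}(\cW-\cW_0)\ge0$. Since $\cR\ge0$ and $\rho\cL$ is integrable, Lemma \ref{calib} gives
\[
\int_{x_-}^{x_+}\cR\,dx\le\int_{x_-}^{x_+}(\rho\cL+\cW_0')\,dx .
\]
We sum over the components and use $\int\cW_0'=0$ and \eqref{lagr}.
\end{proof}

\begin{lem}\label{upper}
We have $F^\flat\le14\int\cR$.
\end{lem}

\begin{proof}
Let $g(K)=(K-K^{\lambda-1})_+$ and $G(K)=\int_0^Kg$. We multiply \eqref{ell} by $g(K)$ and integrate over a component. The boundary term is $H^2\partial_xG(K)$. Its lower limit at $x_+$ is nonpositive. Indeed, $G(K)\to0$ if $x_+<1$, while for $x_+=1$ we use that $G$ is bounded and $H^{-2}$ is not integrable. The left endpoint is symmetric. Hence
\[
\int_{\{K<1\}}H^2K_x^2\big(1-(\lambda-1)K^{\lambda-2}\big)dx\le\frac32\int Q(S_+-1)(K^2-K^\lambda)_+ .
\]
Here
\[
(S_+-1)(K^2-K^\lambda)_+=(s-k^2)(k^{2\vartheta-2}-k^2)_+\le2(1-k)_+(s-k)_++2(1-k)_+^2 .
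\]
On $\{K\ge1\}$ we have $(\lambda-1)K^{\lambda-2}\ge1$. Lemma \ref{energy} and \eqref{alg3} therefore yield
\[
F^\flat\le\frac29(\lambda-1)\int H^2K^{\lambda-2}K_x^2+\frac23\int Q(1-k)_+(s-k)_++\Big(\frac16+\frac12\Big)\int Q\Psi\le14\int\cR .\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{Main}}]
By \eqref{PBA}, the left-hand side of \eqref{main} equals $\frac12A+\frac12(D-B-6E+2L^\flat)$. Lemmas \ref{integ} and \ref{upper} give the result.
\end{proof}

\section{Decay Estimates and Uniqueness}

\subsection{Decay in von Mises coordinates}
For $|x|<1$ let $X(x)=\min\{y:\xi(y)=\bar\xi(x)\}$ be the position of the mass level $x$. This function is increasing, and $dX\ge K^{-2/3}dx$ as measures. Fix an even function $\zeta\in C_c^\infty(-\frac12,\frac12)$ with $\zeta\ge0$ and $\int\zeta=1$. For $0<\epsilon\le1$ put $Q_\epsilon=(Q-\epsilon)_+$ and
\[
L_\epsilon=\int_\R Q_\epsilon(x(y))\,dy=\int_{-1}^1Q_\epsilon\,dX,\qquad F_\epsilon=E+L_\epsilon-4E(H),\qquad Y=\int\zeta X .
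\]
These quantities are always finite, and $Y$ serves as a center of the droplet. Since $J\le4$,
\begin{equation}\label{excess}
0\le\int_{-1}^1Q_\epsilon\,(dX-J\,dx)\le L_\epsilon-L^\flat+8\epsilon=F_\epsilon-F^\flat+8\epsilon .
\end{equation}
In the next two lemmas $h$ is a strong solution, and functionals without an argument are evaluated at $u(\tau)$.

\begin{lem}\label{evol}
We have $\frac{dE}{d\tau}\le3E-D$ in the sense of distributions, and at regular times
\begin{equation}\label{univ}
E(u(\tau))+\int_\tau^{\tau+1}D\,d\tau'\lesssim1 .
\end{equation}
The functions $L_\epsilon$ and $Y$ are locally absolutely continuous in $\tau$. The quantity $P_\epsilon:=\frac{dL_\epsilon}{d\tau}+L_\epsilon$ and the center satisfy
\begin{equation}\label{PY}
|P_\epsilon|\lesssim1+D,\qquad |P_\epsilon-P|\lesssim\epsilon^{4/9}(1+D),\qquad \Big|\frac{dY}{d\tau}+Y\Big|\lesssim\sqrt A+\sqrt{F^\flat}.
\end{equation}
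\end{lem}

\begin{proof}
1. We have $E(u)=\Lambda^3E(h)$, $D(u)=\Lambda^{n+7}D(h)$ and $dt=\Lambda^{n+4}d\tau$. The first assertion is thus a consequence of \eqref{enin}. By \eqref{enin} and \eqref{ED}, the function $E(h(t))^{-(n+4)/3}$ is nondecreasing on the regular times, and its derivative is $\gtrsim1$ almost everywhere. So it is $\gtrsim t$, which means that $E(u)\lesssim1$. The bound on $D$ follows by integration.

2. The flux $\mathbf 1_{\{h>0\}}h^nh_{yyy}=-\mathbf 1_{\{h>0\}}h^{n-1}\sigma_y$ belongs to $L^2_{\rm loc}((0,\infty);L^2(\R))$. We may therefore integrate the equation from $-\infty$, using cutoffs whose derivatives tend to zero in $L^2$. We find that $\xi(t,y)$ is locally $H^1$, with $\xi_t=\mathbf 1_{\{h>0\}}h^{n-1}\sigma_y$.

Let $g$ be Lipschitz and piecewise $C^1$ on $[-1,1]$, and constant near each endpoint. Since $h$ is continuous in $L^1$, the function $g(x(t,y))-g(\operatorname{sgn}y)$ has bounded support in $y$, locally uniformly in $t$. Its integral in $y$ is $I_g(h)=-\int g'X$. The chain rule gives $\frac d{dt}I_g(h)=\int g'K^a\sigma_x/\rho$, evaluated at $h$. In the rescaled variables this becomes
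\[
\frac{dI_g}{d\tau}+I_g=\int\frac{g'K^a\sigma_x}\rho .
\]

3. The choice $g=Q_\epsilon$ gives $P_\epsilon=\int_{\{Q>\epsilon\}}K^a\sigma_xQ_x/\rho\,dx$. The first two bounds in \eqref{PY} follow from \eqref{Bbound} and the Cauchy--Schwarz inequality. The choice $g'=-\zeta$ gives
\[
\frac{dY}{d\tau}+Y=-\int\frac{\zeta K^a(\sigma_x-Q_x)}\rho+\int\zeta x(K^a-1).
\]
On the support of $\zeta$ we have $K\lesssim1$ by \eqref{univ}. Also $|K^a-1|\le|K-1|$. The last bound follows from \eqref{PBA} and Lemma \ref{energy}.
\end{proof}

\begin{lem}\label{decay}
For $0<\epsilon\le1$ and regular times $\tau_1<\tau$,
\begin{equation}\label{gron}
F_\epsilon(u(\tau))+\frac12\int_{\tau_1}^\tau e^{(\tau'-\tau)/28}A\,d\tau'\le e^{(\tau_1-\tau)/28}F_\epsilon(u(\tau_1))+C\epsilon^{4/9},
\end{equation}
where $C$ depends only on $n$. Moreover,
\begin{equation}\label{all}
F^\flat+|F_\epsilon|+Y^2\lesssim e^{(\tau_1-\tau)/28}\big(|F_\epsilon(u(\tau_1))|+Y(u(\tau_1))^2\big)+\epsilon^{4/9}.
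\end{equation}
\end{lem}

\begin{proof}
Lemma \ref{evol}, Theorem \ref{Main} and \eqref{excess} give, in the sense of distributions,
\begin{align*}
\frac{dF_\epsilon}{d\tau}&\le-(D-P-3E+L^\flat)-(F_\epsilon-F^\flat)+(P_\epsilon-P)\\
&\le-\frac12A-\frac1{28}F_\epsilon+C\epsilon^{4/9}(1+D).
\end{align*}
We multiply by $e^{\tau/28}$, integrate, and use \eqref{univ}. This proves \eqref{gron}. Since $0\le F^\flat\le F_\epsilon+8\epsilon$, the quantities $F^\flat$, $|F_\epsilon|$ and the integral in \eqref{gron} are all bounded by the right-hand side of \eqref{all}. By \eqref{PY} and the Cauchy--Schwarz inequality,
\[
Y(u(\tau))^2\lesssim e^{2(\tau_1-\tau)}Y(u(\tau_1))^2+\int_{\tau_1}^\tau e^{\tau'-\tau}(A+F^\flat)\,d\tau' .
\]
The bound on $Y$ follows.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{Main2}}]
As $\epsilon\downarrow0$, $F_\epsilon$ increases to $F$. Thus \eqref{gron} gives the first assertion. For the second, let $\tau\to\infty$ in \eqref{all}, and then let $\epsilon\to0$.
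\end{proof}

\subsection{Decay and uniqueness in physical coordinates}

\begin{lem}\label{phys}
Let $u\in\cU$ with $E(u)\lesssim1$, let $0<\epsilon\le1$, and put $\omega=(F_\epsilon+9\epsilon)^{1/2}+|Y|$. Then
\[
\|u-H\|_{L^1}+\|u-H\|_{L^\infty}+\|(u-H)_y\|_{L^2}\lesssim\omega^{1/12}.
\]
\end{lem}

\begin{proof}
The left-hand side is bounded, so we may assume that $\omega$ is small. By \eqref{excess}, $\epsilon\le\omega^2$ and $F^\flat\le\omega^2$. Lemma \ref{energy} gives $\int Q|J-1|\lesssim\omega$. Using \eqref{excess} again, we obtain
\[
\int_{-1}^1Q_\epsilon\,|d(X-x)|\lesssim\omega,\qquad E-E(H)=F^\flat-\int Q(J-1)\lesssim\omega .
\]
The interval $I=\{Q\ge\sqrt\omega\}$ contains the support of $\zeta$, and $Q_\epsilon\ge\frac12\sqrt\omega$ on it. Since $\int\zeta(X-x)=Y$, it follows that $|X-x|\lesssim\sqrt\omega$ on $I$. Outside $I$ we have $H\lesssim|x|\rho=|Q_x|$, so the mass of $H$ there is $\lesssim\sqrt\omega$. The formula $\xi(y)=\int_{\{X\le y\}}H\,dx$ now shows that $\|\xi-\bar\xi\|_{L^\infty(\R)}\lesssim\sqrt\omega$. By interpolation,
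\[
\|u-H\|_{L^\infty}\lesssim\|\xi-\bar\xi\|_{L^\infty}^{1/3}\|(u-H)_y\|_{L^2}^{2/3}\lesssim\omega^{1/6}.
\]
The masses agree, so $\|u-H\|_{L^1}=2\int_{-1}^1(H-u)_+\,dy\lesssim\omega^{1/6}$. Finally, $H''\in L^1$, because $H'$ is bounded and $H''$ changes sign at most twice. Hence
\[
\|(u-H)_y\|_{L^2}^2=2\big(E-E(H)\big)+2\int_{-1}^1H''(u-H)\,dy\lesssim\omega^{1/6}.\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{Main3}}]
The left-hand side of \eqref{conv} is the quantity estimated in Lemma \ref{phys}, with $u=u(\tau)$. It is lower semicontinuous in time, so it suffices to consider regular times. Fix a regular $\tau_1$. By \eqref{all}, $\limsup_{\tau\to\infty}\omega\lesssim\epsilon^{2/9}$ for every $\epsilon$. Lemma \ref{phys} and \eqref{univ} give \eqref{conv}.

Suppose now that $L$ is finite at one time. The bound on $P_\epsilon$ in \eqref{PY} is uniform in $\epsilon$, so $L$ is finite at all times. Letting $\epsilon\to0$ in \eqref{all} and in Lemma \ref{phys}, we bound the left-hand side of \eqref{conv} by $O(\Lambda^{-1/672})$. Since $n+4\le6$, the theorem follows.
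\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{Main4}}]
The function $h(t)$ is nonnegative, has mass $M$, and tends to $M\delta_0$. The positions $X$ associated with $h(t)$ therefore tend to zero, locally uniformly in $x\in(-1,1)$. Thus
\[
e^\tau L_\epsilon(u(\tau))=L_\epsilon(h(t))\to0,\qquad e^\tau Y(u(\tau))=Y(h(t))\to0\qquad\text{as }\tau\to-\infty .
\]
By \eqref{PY} and \eqref{univ},
\[
L_\epsilon(u(\tau))=\int_{-\infty}^\tau e^{\tau'-\tau}P_\epsilon\,d\tau'\lesssim1,
\]
uniformly in $\epsilon$ and $\tau$. Hence $F\lesssim1$ at all regular times. In \eqref{gron} we let $\epsilon\to0$ and then $\tau_1\to-\infty$. This gives $F=F^\flat=A=0$ for almost every $\tau$. By \eqref{PY}, $e^\tau Y$ is constant, and so $Y=0$. Lemma \ref{phys} with $\epsilon\to0$ yields $u(\tau)=H$ for almost every $\tau$. By continuity, $h=h_*$.
\end{proof}

\section{Appendix A}

Recall that $K=k^\vartheta$ and $J=\min\{k^{-2\vartheta/3},4\}$, and that $\Gamma$ is defined in Lemma \ref{energy}.

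\begin{lem}\label{alg}
For all $k>0$ and $s\ge0$, the functions in \eqref{Fi} satisfy
\begin{gather}
2F_1+F_2+2(\br4-\br1)\ge0,\label{alg1}\\
\tfrac25F_1+F_4\ge\tfrac1{21}\Psi+\tfrac15(1-k)_+(s-k)_+,\label{alg2}\\
\Psi\ge2\Gamma,\qquad \Psi\ge4(1-k)_+^2 .\label{alg3}
\end{gather}
\end{lem}

\begin{proof}
Write $\vartheta=1+\theta$ with $0\le\theta\le\frac18$, and put $v=s-k$. Then $m=\frac83-\frac{22}3\theta\ge\frac74$ and $2\gamma\vartheta=\frac23+\frac{38}3\theta\le\frac94$.

{\it Step 1. Proof of \eqref{alg1}.} By \eqref{m}, $2j\vartheta=2\gamma\vartheta+2+a\vartheta$. So the left-hand side equals
\begin{multline*}
(2m-2\gamma\vartheta)(\br4-\br3)+2(\br3-\br2)+a\vartheta(\br3-\br{a\vartheta})\\
+\tfrac12(1-k)^2(k^2+2k+3)-v^2(3-2s-4k).
\end{multline*}
The first line is nonnegative, and so is the second if $k\ge\frac34$. Let $k<\frac34$. If $v\ge0$, then
\[
v^2(3-2s-4k)=v^2\big(3(1-2k)-2v\big)\le(1-2k)_+^3\le(1-k)^2 .
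\]
If $v<0$, then $v^2(3-2s-4k)\le k^2(3-4k)\le4k^2(1-k)^2$, and $8k^2\le k^2+2k+3$ on $[0,\frac34]$. In both cases the second line is nonnegative.

{\it Step 2. Lower bounds for $\Psi$.} The coefficients of $\br4$ and $\br3$ in $\Psi$ are
\[
c_4=\tfrac{26}{15}+\tfrac{146}{15}\theta\in(0,3),\qquad c_3=\tfrac85-\tfrac{22}5\theta\in(0,\tfrac85].
\]
They satisfy $c_4+c_3=2(2\vartheta-1)+\frac43\vartheta$. Since $2\vartheta<3$, monotonicity of $\br p$ gives
\[
\Psi-2\Gamma=c_4\br4+c_3\br3-2(2\vartheta-1)\br{2\vartheta-1}-\tfrac43\vartheta\br{2\vartheta}\ge0 .
\]
We next prove
\begin{equation}\label{Psi}
\Psi\ge\frac{21}{16}\frac{(k^2-1)^2}k\quad\text{for }k\ge1,\qquad \Psi\ge\frac{21}5(1-k)^2\quad\text{for }k\le1,
\end{equation}
which contains the second part of \eqref{alg3}.

If $J=4$, then $k<1$ and $\Psi\ge6-\frac14c_4-\frac13c_3>\frac{21}5$. If $J<4$, we compare $\Psi$ with
\[
\Psi_0=\tfrac{26}{15}\br4+\tfrac85\br3-2(k-1)+2(k^{-2/3}-1).
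\]
We have $\br3\le\br4$, $k^{1+2\theta}-k\le2\theta(k^2-k)$ and $k^{-2\vartheta/3}-k^{-2/3}\ge-\frac23\theta\log k$. Therefore
\[
\Psi-\Psi_0\ge\theta\Big[\frac{16}3\br4-4(k^2-k)-\frac43\log k\Big].
\]
The bracket vanishes at $k=1$, and its derivative $\frac4{3k}(k-1)(4k^3+4k^2-2k+1)$ has the sign of $k-1$. Hence $\Psi\ge\Psi_0$.

Now $\Psi_0(1)=\Psi_0'(1)=0$ and $\Psi_0''=\frac{26}5k^2+\frac{16}5k+\frac{20}9k^{-8/3}$. For $k\ge1$,
\[
\Psi_0''\ge\frac{42}5k+\frac{20}9k^{-3}\ge\frac{63}8k+\frac{21}8k^{-3}=\Big(\frac{21}{16}\frac{(k^2-1)^2}k\Big)'' .
\]
For $k\le1$, we have $\Psi_0''\ge\frac{42}5k^2+\frac{20}9k^{-2}\ge2\sqrt{56/3}>\frac{42}5$. Two integrations give \eqref{Psi}.

{\it Step 3. Proof of \eqref{alg2}.} By \eqref{m},
\[
\tfrac25F_1+F_4=N+\Psi,\qquad N=\tfrac25v^2(s+2k)+2(k^2-k^{2\theta})v .
\]
If $k\ge1$, then $0\le k^2-k^{2\theta}\le k^2-1$. By \eqref{Psi},
\[
N\ge\frac45kv^2-2(k^2-1)|v|\ge-\frac54\frac{(k^2-1)^2}k\ge-\frac{20}{21}\Psi .
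\]
If $k<1$ and $v\le0$, then $N\ge0$. If $k<1$ and $v>0$, we use $k^{2\theta}\le1$ and $v^3\ge2(1-k)v^2-(1-k)^2v$ to get
\[
N-\frac15(1-k)v\ge\frac25\Big[(2+k)v^2-2(1-k)\Big(\frac{13}4+2k\Big)v\Big]\ge-\frac25\,\frac{(\frac{13}4+2k)^2}{2+k}\,(1-k)^2 .
\]
The last fraction increases with $k$ and equals $\frac{147}{16}<10$ at $k=1$. The right-hand side is thus at least $-4(1-k)^2\ge-\frac{20}{21}\Psi$. This proves \eqref{alg2} in all cases.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGK} F. B. Belgacem, M. V. Gnann and C. Kuehn, A dynamical systems approach for the contact-line singularity in thin-film flows, arXiv:1602.02733.

\bibitem{BBD} E. Beretta, M. Bertsch and R. Dal Passo, Nonnegative solutions of a fourth-order nonlinear degenerate parabolic equation, \emph{Arch. Rational Mech. Anal.} 129 (1995), 175--200.

\bibitem{B1} F. Bernis, Finite speed of propagation and continuity of the interface for thin viscous flows, \emph{Adv. Differential Equations} 1 (1996), 337--368.

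\bibitem{B2} F. Bernis, Finite speed of propagation for thin viscous flows when $2\le n<3$, \emph{C. R. Acad. Sci. Paris S\'er. I} 322 (1996), 1169--1174.

\bibitem{B3} F. Bernis, Integral inequalities with applications to nonlinear degenerate parabolic equations, in \emph{Nonlinear Problems in Applied Mathematics}, SIAM, 1996, 57--65.

\bibitem{BF} F. Bernis and A. Friedman, Higher order nonlinear degenerate parabolic equations, \emph{J. Differential Equations} 83 (1990), 179--206.

\bibitem{BPW} F. Bernis, L. A. Peletier and S. M. Williams, Source type solutions of a fourth order nonlinear degenerate parabolic equation, \emph{Nonlinear Anal.} 18 (1992), 217--234.

\bibitem{BW} A. J. Bernoff and T. P. Witelski, Linear stability of source-type similarity solutions of the thin film equation, \emph{Appl. Math. Lett.} 15 (2002), 599--606.

\bibitem{BP} A. L. Bertozzi and M. Pugh, The lubrication approximation for thin viscous films: regularity and long-time behavior of weak solutions, \emph{Comm. Pure Appl. Math.} 49 (1996), 85--123.

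\bibitem{CU} E. A. Carlen and S. Ulusoy, Asymptotic equipartition and long time behavior of solutions of a thin-film equation, \emph{J. Differential Equations} 241 (2007), 279--292.

\bibitem{CT} J. A. Carrillo and G. Toscani, Long-time asymptotics for strong solutions of the thin film equation, \emph{Comm. Math. Phys.} 225 (2002), 551--571.

\bibitem{DF} N. De Nitti and J. Fischer, Sharp criteria for the waiting time phenomenon in solutions to the thin-film equation, arXiv:1907.05342.

\bibitem{GGKO} L. Giacomelli, M. V. Gnann, H. Kn\"upfer and F. Otto, Well-posedness for the Navier-slip thin-film equation in the case of complete wetting, \emph{J. Differential Equations} 257 (2014), 15--81.

\bibitem{GGO} L. Giacomelli, M. V. Gnann and F. Otto, Regularity of source-type solutions to the thin-film equation with zero contact angle and mobility exponent between $3/2$ and $3$, \emph{European J. Appl. Math.} 24 (2013), 735--760.

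\bibitem{G} M. V. Gnann, Well-posedness and self-similar asymptotics for a thin-film equation, \emph{SIAM J. Math. Anal.} 47 (2015), 2868--2902.

\bibitem{GI} M. V. Gnann and S. Ibrahim, Well-posedness and stability of the self-similar profile for a thin-film equation with gravity, arXiv:2602.16549.

\bibitem{GW} M. V. Gnann and A. C. Wisse, Classical solutions to the thin-film equation with general mobility in the perfect-wetting regime, arXiv:2310.20400.

\bibitem{I} S. Iyer, On global-in-$x$ stability of Blasius profiles, \emph{Arch. Ration. Mech. Anal.} 237 (2020), 951--998.

\bibitem{JM} A. J\"ungel and D. Matthes, An algorithmic construction of entropies in higher-order nonlinear PDEs, \emph{Nonlinearity} 19 (2006), 633--659.

\bibitem{La} R. S. Laugesen, New dissipated energies for the thin fluid film equation, \emph{Commun. Pure Appl. Anal.} 4 (2005), 613--634.

\bibitem{LW} Y. Li and Y. Wang, Asymptotic stability of steady Prandtl equations with suction, arXiv:2609.25702.

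\bibitem{MMT} M. Majdoub, N. Masmoudi and S. Tayachi, Uniqueness for the thin-film equation with a Dirac mass as initial data, \emph{Proc. Amer. Math. Soc.} 146 (2018), 2623--2635.

\bibitem{MMS} D. Matthes, R. J. McCann and G. Savar\'e, A family of nonlinear fourth order equations of gradient flow type, \emph{Comm. Partial Differential Equations} 34 (2009), 1352--1397.

\bibitem{S} C. Seis, The thin film equation close to self-similarity, arXiv:1709.01306.

\bibitem{SW} C. Seis and D. Winkler, Invariant manifolds for the thin film equation, arXiv:2212.02262.

\bibitem{SH} N. F. Smyth and J. M. Hill, High-order nonlinear diffusion, \emph{IMA J. Appl. Math.} 40 (1988), 73--86.

\bibitem{TC} R. Taranets and M. Chugunova, Contact-point behaviour and uniqueness of weak solutions to the thin-film equation, arXiv:2612.00506.

\end{thebibliography}

\end{document}
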